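\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Stable Signal Recovery from\\ the Optimal Number of Fourier Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vector $x_0\in\C^m$ is observed through $n$ of its discrete Fourier
coefficients, chosen at random and perturbed by an error of size $\epsilon$.
How large must $n$ be for $\ell_1$ minimization to recover every $S$-sparse
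$x_0$ to within the noise level?

Cand\`es, Romberg and Tao showed that $n$ of order $S(\log m)^6$ is enough.
The best bound so far, due to Burstein, Iosevich and Krause, has order
$S\log S\log(m/S)$. We prove that $n\ge C\,S\log m$ is enough, for every $m$
and every $S$. With high probability, the minimizer $x^\sharp$ then satisfies
\[
\|x^\sharp-x_0\|_2\le C\epsilon+\|x_0-x_{0,S}\|_1/\sqrt S
\]
for all signals and all errors at once, where $x_{0,S}$ is the best $S$-term
approximation of $x_0$. For this estimate the order $S\log m$ is optimal as
soon as $S$ exceeds a constant. This settles the recovery form of a conjecture
of Rudelson and Vershynin. The proof gives a lower isometry bound, and does not
give the two-sided restricted isometry property.
\end{abstract}

%----------------------------------------------------------------------
\section{Introduction}

\subsection{Stable recovery and the Fourier ensemble}

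Let $A$ be an $n\times m$ matrix with unit-normed columns, and let $y=Ax_0+e$
with $\|e\|_2\le\epsilon$. Cand\`es, Romberg and Tao \cite{CRT} studied the
solutions $x^\sharp$ of
\[
(P_2)\qquad \min\ \|x\|_1\quad\text{subject to}\quad\|Ax-y\|_2\le\epsilon .
\]
Let $\delta_S$ be the least $\delta$ such that
$|\,\|Ax\|_2^2-\|x\|_2^2|\le\delta\|x\|_2^2$ for all $S$-sparse $x$. Their main
result is that if $\delta_{3S}+3\delta_{4S}<2$, then
\begin{equation}\label{eq:crt}
\|x^\sharp-x_0\|_2\le C_1\,\epsilon+C_2\,\frac{\|x_0-x_{0,S}\|_1}{\sqrt S}
\qquad\text{for all }x_0\text{ and }e,
\end{equation}
where $x_{0,S}$ retains the $S$ largest entries of $x_0$.

The numerical condition has since been made sharp: $\delta_{2S}<1/\sqrt2$
suffices \cite{CZ}, and no larger constant does \cite{DG}. This leaves the
question of how large $S$ can be in \eqref{eq:crt} for the two main examples of
\cite{CRT}. For Gaussian matrices the range given there has the right order.
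For random rows of the discrete Fourier transform the range given there is
$S\le cn/(\log m)^6$, and the right order has remained open. We show that it is
$n/\log m$.

\subsection{Stable recovery from the fewest measurements}

Let $G$ be an abelian group of order $m\ge2$ that is generated by $r$ elements.
We index its characters by $G$ itself, additively and in such a way that
$\chi_\xi(t)=\chi_t(\xi)$. The main case is $G=\Z_m$, where $r=1$ and
$\chi_\xi(t)=e^{2\pi i\xi t/m}$. Let $\Omega$ be a uniformly random subset of
$G$ of size $n$. The \emph{Fourier ensemble} is the matrix
\[
(Ax)(t)=n^{-1/2}\sum_{\xi\in G}x(\xi)\chi_\xi(t),\qquad t\in\Omega .
\]
Throughout, $C$ and $c$ are positive absolute constants which may change from
line to line.

\begin{theorem}\label{th:main}
Let $S\ge1$ be an integer, let $0<\eta<1$, and suppose that
\begin{equation}\label{eq:n}
n\ge C\,r\,S\log(m/\eta).
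\end{equation}
Then with probability at least $1-\eta$ the following holds. For every
$x_0\in\C^G$ and every $e$ with $\|e\|_2\le\epsilon$, every solution of $(P_2)$
satisfies
\[
\|x^\sharp-x_0\|_2\le C\,\epsilon+\frac{\|x_0-x_{0,S}\|_1}{\sqrt S}.
\]
\end{theorem}

In particular, all $S$-sparse vectors are recovered exactly from noiseless
data. Theorem~\ref{th:main} follows from a one-sided uniform uncertainty
principle.

\begin{theorem}\label{th:lower}
Under \eqref{eq:n}, with probability at least $1-\eta$,
\[
\|Ah\|_2\ge c\,\|h\|_2\qquad\text{for every $h$ with }\|h\|_1\le\sqrt S\,\|h\|_2 .
\]
\end{theorem}

For the discrete Fourier transform the range of $S$ is the best possible, even
when $n$ is proportional to $m$. The following converse combines known ideas.

\begin{theorem}\label{th:sharp}
Let $G=\Z_m$ and $1\le n\le m/2$. If \eqref{eq:crt} holds for $\epsilon=0$ with
probability at least $1/2$, then $S\le C\,C_2^2\max(1,\,n/\log m)$.
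\end{theorem}

\subsection{Examples}

\begin{itemize}
\item \emph{Signals and images.} For the discrete Fourier transform of any
length, prime or composite, $CS\log m$ random coefficients suffice with
probability $1-1/m$. For a $d$-dimensional array with $m$ entries we have
$r\le d$, so $CdS\log m$ coefficients suffice. The count $S\log m$ was known for
the recovery of one signal fixed in advance \cite{CRT0}. Here a single set
$\Omega$ serves for all signals.

\item \emph{The Walsh transform.} For $G=\Z_2^r$ the bound is $CS(\log m)^2$.
When $S=m^\alpha$ with $0<\alpha<1$ fixed, this many random rows are necessary
\cite{BLLMR}. So the factor $r$ in \eqref{eq:n} cannot be dropped.

\item \emph{Half of the trigonometric system.} Let $G=\Z_m$ and
$n=\lfloor m/2\rfloor$, and apply Theorem~\ref{th:lower} to the kernel of $A$.
With high probability, every function $h$ in the span of a random half of the
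characters obeys $\|h\|_{L^2}\le C\sqrt{\log m}\,\|h\|_{L^1}$ for the uniform
probability measure. For general bounded orthonormal systems the best known
factor is $\sqrt{\log m\log\log m}$ \cite{Tal,BIK2}.
\end{itemize}

\subsection{Prior work and what is new}

The bound $S(\log m)^6$ comes from the restricted isometry estimate of
Cand\`es and Tao \cite{CT}. It was lowered by Rudelson and Vershynin \cite{RV},
by Cheraghchi, Guruswami and Velingker \cite{CGV}, by Bourgain \cite{Bou}, and
by Haviv and Regev \cite{HR}, who reached $S(\log S)^2\log m$. The conjecture
that $S\log m$ rows suffice goes back to \cite{RV}; see also \cite{BLLMR}.
Bandeira, Lewis and Mixon \cite{BLM} used subgroups and a coupon collector
argument to obtain a lower bound of this order. Our proof of
Theorem~\ref{th:sharp} uses intervals in the same way.

The closest work is that of Burstein, Iosevich and Krause \cite{BIK}. They prove
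the restricted isometry property with $CS\log(2S)\log(2em/S)$ rows, for every
unitary matrix whose entries have equal modulus. For the discrete Fourier
transform, Theorem~\ref{th:main} saves a factor of order
$\min(\log S,\log(m/S))$ in the resulting recovery guarantee. This is a full
factor $\log m$ when $S=m^\alpha$. All of these earlier proofs apply equally to
the Walsh matrix, for which the bound of \cite{BIK} is sharp \cite{BLLMR}. Any
improvement must therefore use the structure of the group.

The main new step is Proposition~\ref{pr:rect}. It concerns submatrices
$T\times E$ of the Fourier matrix whose entries have nearly the largest sum that
Parseval's identity allows. Put $D=|T||E|/m$. One can locate much of $T$ by
sampling about $D\log m$ points of $E$, which takes $D(\log m)^2$ bits. We show
that $O(rD\log m)$ bits are enough. For small $D$ we use Sanders' form of
Freiman's theorem \cite{San} and a growth argument. For large $D$ we sample only
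$O(D)$ points from each of $T$ and $E$. The two resulting approximations may be
wrong on a constant fraction of the group, but the product of the associated
operators is accurate in operator norm.

Several tools are borrowed. Sampling characters is Maurey's method \cite{Pis},
as in \cite{RV}. The decomposition by amplitude comes from \cite{Bou,HR}, and
the use of one run of exponential weights across all amplitudes appears in
\cite{BIK}. The soft-thresholding iteration of Section~\ref{sec:lower} is a
relative of the linearized Bregman iteration \cite{YOGD}. Lemma~\ref{lem:energy}
should be compared with Chang's lemma \cite{Cha} and with the dimension bounds
for sets of large energy in \cite{San0,SY,SS}, all of which carry a logarithm
that we cannot afford. The greedy removal in Section~\ref{sec:large} is a weak
regularity argument in the style of \cite{FK}. The calculation in
Section~\ref{sec:noise} was suggested by the norm estimates for deformed
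creation operators in \cite{BS}. That one-sided estimates suffice for recovery
is well known; see for instance \cite{KT}.

%----------------------------------------------------------------------
\section{Proofs}

\subsection{Proof of Theorem~\ref{th:main}: reduction to Theorem~\ref{th:lower}}

Apply Theorem~\ref{th:lower} with $16S$ in place of $S$. Then every $h$
satisfies
\[
\|h\|_2\le\frac{\|h\|_1}{4\sqrt S}+c^{-1}\|Ah\|_2 .
\]
Take $h=x^\sharp-x_0$, put $\sigma=\|x_0-x_{0,S}\|_1$, and let $T_0$ be the
support of $x_{0,S}$. The tube and cone constraints of \cite{CRT}, which follow
from feasibility and from $\|x^\sharp\|_1\le\|x_0\|_1$, are
$\|Ah\|_2\le2\epsilon$ and $\|h_{T_0^c}\|_1\le\|h_{T_0}\|_1+2\sigma$. Hence
$\|h\|_1\le2\sqrt S\|h\|_2+2\sigma$, and so
$\|h\|_2\le4c^{-1}\epsilon+\sigma/\sqrt S$. \qed

\subsection{Short descriptions}

Norms on $G$ are taken with respect to counting measure, and
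$\hat g(\xi)=m^{-1/2}\sum_tg(t)\overline{\chi_\xi(t)}$. If $\hat f=h$, then
$Ah=\sqrt{m/n}\,f|_\Omega$. So Theorem~\ref{th:lower} asserts that
\begin{equation}\label{eq:goal}
\sum_{t\in\Omega}|f(t)|^2\ge c\,\frac nm
\qquad\text{whenever}\qquad\|f\|_2=1,\quad\|\hat f\|_1\le\sqrt S .
\end{equation}
We may assume that $S$ is a power of two. Since $n\le m$, condition
\eqref{eq:n} also lets us assume that $m$ is large and $S\le m$.

We shall encode certain sets and functions by binary strings, with a decoding
rule that depends only on $G$. The \emph{cost} of an object is the length of its
string. The string records the choices made in constructing the object, so
costs add, up to a constant factor, when constructions are combined. A group
element costs $O(\log m)$. The string also records the numerical parameters,
which are powers of two or integers up to $m$; their cost is absorbed in the
bounds stated below.

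Write $\|g\|_W=m^{-1/2}\|\hat g\|_1$, so that $\|g\|_\infty\le\|g\|_W$. If
$\|g\|_W\le M$, then $g$ is a convex combination of the $4m$ functions
$2M\omega\chi_\xi$ with $\omega\in\{\pm1,\pm i\}$. Let $g_k$ be the average of
$k$ independent draws from this combination. Given $M$, each outcome costs
$O(k\log m)$. For every $t$, independence and Hoeffding's inequality \cite{Hoe}
give
\begin{equation}\label{eq:maurey}
\E|g_k(t)-g(t)|^2\le\frac{4M^2}k,\qquad
\PP\big(|g_k(t)-g(t)|>\tau\big)\le4e^{-k\tau^2/(16M^2)} .
\end{equation}

The proof of \eqref{eq:goal} rests on the first of the next two propositions,
which in turn follows from the second. In both, $\gamma\le1/2$ is a power of
two and $1\le\ell\le m$ is an integer.

\begin{proposition}\label{pr:approx}
Suppose that $\|u\|_\infty\le\ell^{-1/2}$ and $\|u\|_1\le\ell^{1/2}$. Then there
is a function $v$ of cost at most $\gamma^{-C}r(1+S\ell/m)\log m$ such that
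\[
\hat u-\hat v=g_1+g_2,\qquad\|g_1\|_\infty\le\gamma/\sqrt S,\qquad\|g_2\|_2\le\gamma .
\]
\end{proposition}

\begin{proposition}\label{pr:rect}
Let $s\ge1$ be a power of two, let $D=s\ell/m$, and for $T,E\subset G$ put
\[
\beta(T,E)=\frac1{\sqrt{ms\ell}}\,\Big|\sum_{\xi\in T}\sum_{t\in E}\chi_\xi(t)\Big| .
\]
Suppose that $|T|\le s$, $|E|\le\ell$ and $\beta(T,E)\ge\gamma$. Then there is a
set $T'$ of cost at most $\gamma^{-C}rD\log m$ with $|T'|\le\gamma^{-C}s$ and
$|T\cap T'|\ge\gamma^Cs$.
\end{proposition}

\subsection{Proof of Theorem~\ref{th:lower}}\label{sec:lower}

Let $\theta_j=2^{-j}\sqrt{S/m}$, where $j$ runs from $0$ to the first index with
$10\theta_j\le m^{-1/2}$. A function $f$ as in \eqref{eq:goal} has
$\|f\|_W\le\theta_0$. We first show that there are functions $z_j$ such that
\begin{equation}\label{eq:z}
\sum_j\theta_j^2|B_j|\le10^{-10}
\qquad\text{and}\qquad
\sum_j\theta_j^2K_j\le Cr\,\frac Sm\log m,
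\end{equation}
where $B_j=\{|f-z_j|>2\theta_j\}$ and $K_j$ is the cost of $(z_0,\dots,z_j)$. We
then show that no function with such approximations can be small on $\Omega$.

\paragraph{Step 1: approximation at every amplitude.}
Let $\Sigma U$ be the function obtained by soft thresholding $\hat U$ at
$S^{-1/2}$, that is,
$\widehat{\Sigma U}=(|\hat U|-S^{-1/2})_+\,\hat U/|\hat U|$. Put
\[
F(U)=\re\ip Uf-\tfrac12\|\Sigma U\|_2^2 .
\]
This function is differentiable, with gradient $f-\Sigma U$. We have $F(0)=0$.
Also $F\le3/2$, because $\re\ip{U-\Sigma U}f\le\|\hat f\|_1/\sqrt S\le1$.

Let $L$ be a large constant and $U_{-1}=0$. Let $u_j$ maximize
$F(U_{j-1}+u)-\theta_j\|u\|_1$ subject to $\|u\|_\infty\le L\theta_j$, and put
$U_j=U_{j-1}+u_j$ and $w_j=\theta_j\|u_j\|_1$. Comparison with $u=0$ gives
$w_j\le F(U_j)-F(U_{j-1})$, so $\sum w_j\le3/2$. Wherever $|u_j|<L\theta_j$,
optimality forces $|f-\Sigma U_j|\le\theta_j$. Therefore
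\begin{equation}\label{eq:ideal}
\sum_j\theta_j^2\,\big|\{|f-\Sigma U_j|>\theta_j\}\big|\le\sum_j\frac{w_j}L\le\frac3{2L}.
\end{equation}
Moreover,
\begin{equation}\label{eq:U}
\|U_j\|_2^2\le2\sum_{i\le l}\|u_i\|_1\|u_l\|_\infty\le4L\sum_iw_i\le6L .
\end{equation}

\paragraph{Step 2: cheap approximations.}
Let $\ell_i=\max(1,\lceil w_i/(L\theta_i^2)\rceil)\le m$ and
$b_i=L\theta_i\sqrt{\ell_i}$. Then $\sum\theta_i^2\ell_i\le3$, and $u_i/b_i$
satisfies the hypothesis of Proposition~\ref{pr:approx} with $\ell=\ell_i$. Let
$C_*$ be the exponent in that proposition. Put
$\gamma_k=\gamma\,2^{-\lfloor k/C_*\rfloor}$, with $\gamma$ a small constant. For
$j\ge i$, let $v_{ij}$ approximate $u_i/b_i$ with accuracy $\gamma_{j-i}$, and
set
\[
V_j=\sum_{i\le j}b_iv_{ij},\qquad z_j=\Sigma V_j,\qquad
\rho_j=\sum_{i\le j}b_i\gamma_{j-i}.
\]
By Young's inequality, $\sum\rho_j^2\le CL^2\gamma^2$. In particular
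$\rho_j\le1/2$ if $\gamma$ is small enough.

Now $\hat U_j-\hat V_j=g_1+g_2$, with $\|g_1\|_\infty\le\rho_j/\sqrt S$ and
$\|g_2\|_2\le\rho_j$. Soft thresholding is $1$-Lipschitz. Subtracting $g_1$ from
$\hat U_j$ changes the thresholded value only where $|\hat U_j|\ge1/(2\sqrt S)$,
and by \eqref{eq:U} there are at most $24LS$ such frequencies. Hence
$\|z_j-\Sigma U_j\|_2\le(1+\sqrt{24L})\rho_j$. With \eqref{eq:ideal} and
Chebyshev's inequality this gives
\[
\sum_j\theta_j^2|B_j|\le\frac3{2L}+CL^3\gamma^2 .
\]
Choosing first $L$ and then $\gamma$ yields the first bound in \eqref{eq:z}. The
cost of $v_{il}$ is now at most $C2^{l-i}r(1+S\ell_i/m)\log m$, so
\begin{align*}
\sum_j\theta_j^2K_j
&\le Cr\log m\sum_i\Big(1+\frac{S\ell_i}m\Big)\sum_{l\ge i}2^{l-i}\sum_{j\ge l}\theta_j^2\\
&\le Cr\log m\sum_i\theta_i^2\Big(1+\frac{S\ell_i}m\Big)\le Cr\,\frac Sm\log m .
\end{align*}
This proves \eqref{eq:z}.

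\paragraph{Step 3: an event that does not depend on $f$.}
Give $\Omega$ a uniformly random order. For any fixed sequence of functions
$z_0,z_1,\dots$, define disjoint sets
\[
G_j=\{|z_j|\ge3\theta_j\}\setminus(G_0\cup\dots\cup G_{j-1}).
\]
Keep the first $\lfloor n|G_j|/(4m)\rfloor$ points of $\Omega\cap G_j$, or all
of them if there are fewer. Visit the kept points of $G_0$, then those of $G_1$,
and so on. To a kept point $t\in G_j$ attach the convex loss
\[
\phi_t(g)=\theta_j|g(t)|+\frac{\theta_j}{|G_j|}\sum_{t'\in G_j}
\Big(\theta_j-\re\frac{g(t')\overline{z_j(t')}}{|z_j(t')|}\Big)_+ ,
\]
which is $2\theta_j$-Lipschitz for the supremum norm. Put
\[
W=\frac n{4m}\sum_j\theta_j^2|G_j| .
\]
This is an upper bound for the sum of $\theta_j^2$ over all kept points.

We use the standard guarantee for exponential weights \cite[Chapter 2]{CL}.
Suppose that the subgradients of the $i$th convex loss, viewed as linear
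functionals, are bounded in absolute value by $M_i$ at each of $N$ given points.
With rate $\kappa$, the rule makes predictions that depend only on earlier
losses. Their total loss exceeds that of any point in the convex hull by at most
$\kappa^{-1}\log N+\frac\kappa2\sum M_i^2$. We apply this to the $4m$ functions
$2\theta_0\omega\chi_\xi$, for which $M_i=4\theta_0\theta_j$, with
$\kappa=(32\theta_0)^{-2}$. The predictions $g_t$ then satisfy
\begin{equation}\label{eq:regret}
\sum_t\phi_t(g_t)\le\sum_t\phi_t(g)+\frac W{128}+C\theta_0^2\log m
\qquad\text{whenever }\|g\|_W\le\theta_0 .
\end{equation}

Call a kept point $t\in G_j$ a \emph{success} if $\phi_t(g_t)\ge\theta_j^2/4$.
Condition on the numbers $|\Omega\cap G_i|$ for $i\le j$ and on the points
visited before $t$. This determines $g_t$, and $t$ is uniform among the
unvisited points of $G_j$. If $|g_t|<\theta_j/2$ on at least half of $G_j$, the
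second term of the loss makes success certain. Otherwise
$|g_t(t)|\ge\theta_j/2$ with probability at least $1/4$, since at most a quarter
of $G_j$ has been visited. In both cases the conditional probability of success
is at least $1/4$.

A binomial or hypergeometric variable $Z$ obeys
$\PP(Z<\frac12\E Z-Cx)\le e^{-x}$ \cite{Hoe}. Apply this first to
$|\Omega\cap G_j|$ and then to the successes. For $x\ge1$, with probability at
least $1-2e^{-x}$,
\begin{equation}\label{eq:success}
\text{the number of successes in $G_j$ is at least }\ \frac{n|G_j|}{32m}-Cx .
\end{equation}
This event involves only $z_0,\dots,z_j$ and the ordered set $\Omega$. At most
$2^K$ sequences $(z_0,\dots,z_j)$ have cost $K$. By a union bound, with
probability at least $1-\eta$, \eqref{eq:success} holds for all $j$, all $K$ and
all sequences of cost $K$, with $x=K+j+\log(C/\eta)$. We work on this event.

\paragraph{Step 4: conclusion.}
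Take any $f$ as in \eqref{eq:goal}, and its sequence $(z_j)$. By \eqref{eq:z}
and \eqref{eq:success},
\[
\sum_t\phi_t(g_t)\ge\frac W{32}-Cr\,\frac Sm\log\frac m\eta .
\]
The disjoint sets $\{5\theta_j\le|f|<10\theta_j\}$ carry at least $3/4$ of
$\|f\|_2^2$. A point of the $j$th set that is not in $B_j$ lies in some $G_i$
with $i\le j$. Hence $\sum\theta_j^2|G_j|\ge3/400-10^{-10}$, and so
$W\ge n/(800m)$.

For $g=f$, the summands in the second term of the loss vanish outside $B_j$.
By Cauchy--Schwarz and the disjointness of the $G_j$,
\begin{align*}
\sum_t\phi_t(f)
&\le\sqrt W\,\|f|_\Omega\|_2+\frac n{4m}\sum_j\sum_{t'\in G_j\cap B_j}\theta_j\big(\theta_j+|f(t')|\big)\\
&\le\sqrt W\,\|f|_\Omega\|_2+\frac n{4m}\big(10^{-10}+10^{-5}\big)
\le\sqrt W\,\|f|_\Omega\|_2+\frac W{128}.
\end{align*}
Now \eqref{eq:regret} gives
$\sqrt W\|f|_\Omega\|_2\ge W/64-Cr(S/m)\log(m/\eta)$, which is at least $W/128$
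by \eqref{eq:n}. This proves \eqref{eq:goal}. It remains to prove the two
propositions. \qed

\subsection{Proof of Proposition~\ref{pr:approx}}

For $k\ge0$ let $s_k=4^{-k}S/\gamma^2$ and
$T_k=\{s_k^{-1/2}<|\hat u|\le2s_k^{-1/2}\}$. Since $\|u\|_2\le1$, we have
$|T_k|\le s_k$. Put $\gamma_k=c'\gamma\,2^{-\lfloor k/C'\rfloor}$. Here $C'$ is a
large constant, and $c'$ is a power of two so small that
$\sum4\gamma_k^2\le\gamma^2/4$.

We cover most of each $T_k$ greedily. Suppose that the part $T$ not yet covered
has more than $\gamma_k^2s_k$ elements. Then $\ip uf\ge\gamma_k^2$, where
$\hat f=s_k^{-1/2}1_T\,\hat u/|\hat u|$. Split each of $\hat f$ and $u$ into the
positive and negative parts of its real and imaginary parts. One of the sixteen
resulting inner products has modulus at least $\gamma_k^2/16$. By convexity we
may replace its two factors by extreme points of the sets
\[
\{0\le\hat f\le s_k^{-1/2}1_T\}\qquad\text{and}\qquad
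\{0\le u\le\ell^{-1/2},\ \|u\|_1\le\ell^{1/2}\}.
\]
These extreme points are $s_k^{-1/2}1_{\tilde T}$ and $\ell^{-1/2}1_E$, with
$\tilde T\subset T$ and $|E|\le\ell$. Thus
$\beta(\tilde T,E)\ge\gamma_k^2/16$ for $s=s_k$. Proposition~\ref{pr:rect}
provides a set of size at most $\gamma_k^{-C}s_k$ and cost at most
$\gamma_k^{-C}r(s_k\ell/m)\log m$ that covers $\gamma_k^Cs_k$ further elements.
The process stops after at most $\gamma_k^{-C}$ rounds.

If $C'\ge2C$, the sizes and costs are geometrically summable in $k$. The union
$T^*$ of all the chosen sets therefore has size at most $\gamma^{-C}S$ and cost
at most $\gamma^{-C}r(1+S\ell/m)\log m$, with a new $C$. On
$\bigcup T_k\setminus T^*$ the function $\hat u$ has $\ell_2$ norm at most
$\gamma/2$. Outside $\bigcup T_k$ it is bounded by $\gamma/\sqrt S$. Finally,
$\|\hat u\|_W\le\sqrt{\ell/m}$. By \eqref{eq:maurey}, some average of
$1+\lfloor16\gamma^{-2}|T^*|\ell/m\rfloor$ draws is within $\gamma/2$ of
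$\hat u$ in $\ell_2(T^*)$. Let $\hat v$ be this average on $T^*$ and zero
elsewhere. \qed

\subsection{Proof of Proposition~\ref{pr:rect}: small $D$}

The quantity $\beta$ is subadditive when $T$ or $E$ is partitioned, and
Parseval's identity gives
\begin{equation}\label{eq:pars}
\beta(T,E)^2\le\frac{|T|}s\cdot\frac{|E|}\ell .
\end{equation}
Also $\gamma\le\beta(T,E)\le\sqrt D$, so additive costs of order $\log m$ are
harmless. In this section we assume that $D\le(\gamma^{-1}\log m)^{C_0}$, where
$C_0$ is the absolute constant fixed in Section~\ref{sec:large}.

The \emph{energy} $\En(X)$ of a set $X$ is the number of solutions of $b+x=y+z$
in $X$.

\begin{lemma}\label{lem:energy}
Let $|T|\le s$ and $K\ge2$. There is a set $T^+$ of cost at most $CrK\log m$
with $|T^+|\le s\exp(C\log^8K)$ and $\En(T\setminus T^+)\le s^3/K$.
\end{lemma}

We prove the lemma at the end of this section. Apply it with $K=256D/\gamma^4$
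to $T$, and likewise to $E$ with $\ell$ in place of $s$. We obtain sets with
$|T^+|\le Rs$ and $|E^+|\le R\ell$, where $R=\exp(C\log^8K)$. Since
$\sum_t|\sum_{\xi\in X}\chi_\xi(t)|^4=m\En(X)$, H\"older's inequality gives
\[
\beta(T\setminus T^+,E)\le\frac{\ell^{3/4}(ms^3/K)^{1/4}}{\sqrt{ms\ell}}
=(D/K)^{1/4}=\gamma/4 .
\]
The same holds with the roles of the two sets exchanged. So $T_0=T\cap T^+$ and
$E_0=E\cap E^+$ satisfy $\beta(T_0,E_0)\ge\gamma/2$. By \eqref{eq:pars},
$|E_0|\ge\gamma^2\ell/4$.

Let $b(\xi)=\sqrt D\,|E_0|^{-1}\sum_{t\in E_0}\chi_\xi(t)$. Then
$\|b\|_2^2\le4s/\gamma^2$ and $\sum_{T_0}|b|\ge\gamma s/2$. By Cauchy--Schwarz,
$|b|\ge\gamma/4$ at no fewer than $\gamma^4s/64$ points of $T_0$. For a tuple
$(t_1,\dots,t_k)$ put $\tilde b(\xi)=\sqrt D\,k^{-1}\sum_i\chi_\xi(t_i)$. Call
the tuple \emph{good} for $E_0$ if $|\tilde b-b|>\gamma/16$ at no more than
$\gamma^4s/128$ points of $T^+$. For a good tuple, the set
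\[
T'=\{\xi\in T^+:|\tilde b(\xi)|\ge\gamma/8\}
\]
satisfies $|T'|\le Cs/\gamma^4$ and $|T\cap T'|\ge\gamma^4s/128$.

We must name a good tuple cheaply. Take
$k=\lceil C\gamma^{-2}D\log(R/\gamma)\rceil$. By the inequalities of Hoeffding
and Markov, at least half of the tuples in $E_0^k$ are good. So the good tuples
form a fraction at least $p=\frac12(\gamma^2/(4R))^k$ of $(E^+)^k$. A random
list of $\lceil m/p\rceil$ tuples misses them with probability at most $e^{-m}$.
There are at most $2^m$ sets $E_0\subset E^+$ with $|E_0|\ge\gamma^2\ell/4$, so
one list contains a good tuple for each of them. Fix such a list as a function
of $T^+$, $E^+$ and the parameters. A position in it costs at most
\[
C\log m+C\gamma^{-2}D\log^2(R/\gamma).
\]
Our assumption on $D$ gives
$\log^2(R/\gamma)\le C\log^{16}(\gamma^{-1}\log m)\le C\gamma^{-1}\log m$. Adding
the cost of $T^+$ and $E^+$, we see that $T'$ costs at most
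$\gamma^{-C}rD\log m$, as required.

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
Suppose that the uncovered part of $T$ has energy greater than $s^3/K$. Among
its nonempty subsets choose $X$ maximizing $\Lambda=\En(X)/|X|^2$. Then
$\Lambda\ge s/K$, so $K_X=|X|^3/\En(X)$ satisfies $1\le K_X\le K|X|/s$. We shall
cover $2^{-10}|X|$ elements of $X$ by a set of cost at most $CrK_X\log m$ and
size at most $|X|\exp(C\log^8K)$. Repeating this proves the lemma, because the
sizes of the successive sets $X$ add up to at most $2^{10}s$.

\emph{A first piece.} By the Balog--Szemer\'edi--Gowers theorem \cite{TV}, there
is $X'\subset X$ with $|X'|\ge(2K_X)^{-C}|X|$ and $|X'+X'|\le(2K_X)^C|X'|$. By
Sanders' theorem \cite[Theorem 1.1]{San}, the set $2X'-2X'$ then contains a
coset progression
\[
\Gamma=H+\{n_1x_1+\dots+n_dx_d:|n_i|\le N_i\},
\]
where $H$ is a subgroup, $d\le C\log^6(2K_X)$, and
$|\Gamma|\ge\exp(-C\log^7(2K_X))|X|$. By the Pl\"unnecke--Ruzsa inequality
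\cite{TV}, $|X'-\Gamma|\le(2K_X)^C|X'|$. Averaging over translates, we find a
translate $\Gamma_0$ of $\Gamma$ with
\[
|\Gamma_0|\le(2K_X)^C|X|,\qquad|X\cap\Gamma_0|\ge\exp(-C\log^7(2K_X))\,|X| .
\]
Every subgroup of $G$ is generated by $r$ elements, so $\Gamma_0$ costs
$O((r+d)\log m)$.

\emph{Doubling the piece.} Let $B\subset X$ have size $\alpha|X|$ with
$0<\alpha\le2^{-10}$, and put $k=\lceil256(\sqrt{K_X}+\alpha K_X)\rceil$. We
claim that there are $x_1,\dots,x_k,y_1,\dots,y_k$ such that
\begin{equation}\label{eq:double}
\Big|X\cap\bigcup_{i,l}(B+x_i-y_l)\Big|\ge2|B| .
\end{equation}
By maximality, deleting one element of $X$ lowers the energy by at least
$\Lambda|X|$. By symmetry among the four positions, each $b\in X$ therefore
occurs in the first position of at least $\Lambda|X|/4$ solutions of $b+x=y+z$.
So at least $\alpha\En(X)/4$ solutions have $b\in B$.

Let $Y\subset X$ with $|Y|\le4|B|$. By H\"older's inequality and maximality, the
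number of solutions with $b\in B$ and $y,z\in Y$ is at most
\[
\big(\En(B)\,\En(X)\,\En(Y)^2\big)^{1/4}\le4\alpha^{3/2}\En(X)\le\alpha\En(X)/8 .
\]
By the symmetry between $y$ and $z$, at least $\alpha\En(X)/16$ solutions have
$b\in B$ and $z\notin Y$. Write $\pi_z=\PP(z\in B+x-y)$, where $x,y$ are
independent and uniform in $X$. We have shown that
\begin{equation}\label{eq:spread}
\sum_{z\in X\setminus Y}\pi_z\ge\frac{|B|}{16K_X}\qquad\text{whenever }|Y|\le4|B| .
\end{equation}

Choose the $x_i$ and $y_l$ independently and uniformly in $X$. Let $N_z$ count
the pairs $(i,l)$ with $z\in B+x_i-y_l$. Given either $x_i$ or $y_l$, this event
has probability at most $\alpha$. Hence $\E N_z=k^2\pi_z$ and
$\E N_z^2\le k^2\pi_z(1+2k\alpha+k^2\pi_z)$, and so
\[
\PP(N_z>0)\ge\frac12\min\Big(1,\frac{k^2\pi_z}{1+2k\alpha}\Big).
\]
Let $Y$ be the set of $z\in X$ at which the minimum equals $1$. If $|Y|\ge4|B|$,
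the left side of \eqref{eq:double} has expectation at least $2|B|$. If not,
\eqref{eq:spread} shows that its expectation is at least
$k^2|B|/(32K_X(1+2k\alpha))\ge2|B|$. This proves the claim.

Start with $B=X\cap\Gamma_0$, and apply \eqref{eq:double} until the density
exceeds $2^{-10}$. This takes $j\le C\log^7(2K_X)$ steps. The densities at least
double at each step, so the number of group elements used is at most
$C(j\sqrt{K_X}+K_X)\le CK_X$. The final piece lies in the sum of $\Gamma_0$ and
the $j$ difference sets $\{x_i-y_l\}$. This sumset costs at most $CrK_X\log m$,
and its size is at most $|\Gamma_0|(CK_X)^{2j}\le|X|\exp(C\log^8K)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:rect}: large $D$}\label{sec:large}

With $c_0$ a small absolute constant, put
\[
\delta=c_0\gamma^2,\qquad\lambda=256\gamma^{-2}\delta^{-3},\qquad
\nu=\delta^{-1}\log m,\qquad J=16\nu^2/\delta^2 .
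\]
We now assume that $D>(\gamma^{-1}\log m)^{C_0}$. The constant $C_0$ is chosen
so large that $D$ exceeds both $J^2$ and the cost of the sets $T^*,E^*$ of
Step 2.

For $T_1\subset T$, define $f_{T_1}$ by $\hat f_{T_1}=s^{-1/2}1_{T_1}$. It is
enough to find some $T_1\subset T$ and a vector $v$ of cost at most
$\gamma^{-C}D\log m$ such that
\begin{equation}\label{eq:v}
\|v\|_2\le1,\qquad|\ip v{f_{T_1}}|\ge\gamma/32 .
\end{equation}
Indeed, the set $T'=\{|\hat v|\ge\gamma/(64\sqrt s)\}$ then has at most
$2^{12}s/\gamma^2$ elements. Its complement contributes at most $\gamma/64$ to
the inner product, so $|T_1\cap T'|\ge2^{-12}\gamma^2s$.

\paragraph{Step 1: two cutoffs.}
Define, in this order,
\begin{align*}
a(t)&=\frac{\sqrt D}s\sum_{\xi\in T}\chi_\xi(t),&E_0&=\{t\in E:|a(t)|\ge\gamma/2\},\\
b(\xi)&=\frac{\sqrt D}\ell\sum_{t\in E_0}\chi_\xi(t),&T_0&=\{\xi\in T:|b(\xi)|\ge\gamma/4\}.
\end{align*}
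Since $\beta(T,E)=|\sum_Ea|/\ell$, we have $\beta(T,E_0)\ge\gamma/2$. In the same
way, $\beta(T_0,E_0)\ge\gamma/4$. Put $p=\min(1,4|a|/\gamma)$ and
$q=\min(1,4|b|/\gamma)$. Then $p=1$ on $E_0$ and $q=1$ on $T_0$, and
\begin{equation}\label{eq:pq}
\|p\|_2^2\le16\ell/\gamma^2,\qquad\|q\|_2^2\le16s/\gamma^2 .
\end{equation}

\paragraph{Step 2: removing the structured part.}
Let $k=\lceil C(J/(\delta\gamma^2))^2\log m\rceil$. Call a set \emph{simple} if
it has the form $\{\re\sum_{i\le k}\omega_i\chi_{t_i}>y\}$, with
$\omega_i\in\{\pm1,\pm i\}$ and $y$ real. A simple set costs $O(k\log m)$. Start
with $T^*=\emptyset$. As long as some simple set $V$ satisfies
\[
\sum_{V\setminus T^*}q^2>\delta|V|+\delta s/J,
\]
replace $T^*$ by $T^*\cup V$. By \eqref{eq:pq}, this stops after at most
$16J/(\delta\gamma^2)$ steps, with $|T^*|\le16s/(\delta\gamma^2)$. The cost of
$T^*$ is at most $(\gamma^{-1}\log m)^C$. We claim that
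\begin{equation}\label{eq:regular}
\sum_{\xi\notin T^*}q(\xi)^2\psi(\xi)\le5\delta
\qquad\text{for all real $\psi$ with }\|\psi\|_W\le J/s,\ \|\psi\|_1\le2 .
\end{equation}
To see this, let $\tau=\delta\gamma^2/(16s)$. By \eqref{eq:maurey}, there is an
average $\psi_k$ of $k$ draws with $\|\psi_k-\psi\|_\infty\le\tau$. The function
$\varphi=(\re\psi_k-\tau)_+$ has simple superlevel sets, and
$\psi-2\tau\le\varphi\le|\psi|\le J/s$. Integrating over the levels gives
$\sum_{\xi\notin T^*}q^2\varphi\le\delta\|\varphi\|_1+\delta\le3\delta$. Since
$2\tau\|q\|_2^2\le2\delta$, the claim follows. We construct $E^*$ from $p$ and
$\ell$ in the same way, and obtain the analogue of \eqref{eq:regular}.

Let $T_1=T_0\setminus T^*$ and $E_1=E_0\setminus E^*$. Two cases are easy. If
$\beta(T_0\cap T^*,E_0)\ge\gamma/16$, then by \eqref{eq:pars} we can take
$T'=T^*$. If $\beta(T_1,E_0\cap E^*)\ge\gamma/16$, then
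$\|1_{E^*}f_{T_1}\|_2\ge\gamma/16$. As $\|f_{T_1}\|_W\le\sqrt{s/m}$, estimate
\eqref{eq:maurey} gives an average of
$\lceil C\gamma^{-2}|E^*|s/m\rceil\le\gamma^{-C}D$ draws that is within
$\gamma/64$ of $f_{T_1}$ in $\ell_2(E^*)$. Its restriction to $E^*$, normalized,
satisfies \eqref{eq:v}. So we may assume that $\beta(T_1,E_1)\ge\gamma/8$.

Let $P$ be multiplication by $p1_{G\setminus E^*}$, and let $Q$ be the Fourier
multiplier with symbol $q1_{G\setminus T^*}$. Then
\begin{equation}\label{eq:PQ}
\|PQf_{T_1}\|_2\ge\beta(T_1,E_1)\ge\frac\gamma8,\qquad
\|PQ\|_{\HS}^2\le\frac{\|p\|_2^2\|q\|_2^2}m\le\frac{256D}{\gamma^4},
\end{equation}
where $\HS$ denotes the Hilbert--Schmidt norm.

\paragraph{Step 3: sampling both sets.}
Take independent Poisson variables $k_\xi$ of mean $\lambda D/s$ for $\xi\in T$,
and $k'_t$ of mean $\lambda D/\ell$ for $t\in E_0$. The functions
\[
\tilde a(t)=\frac1{\lambda\sqrt D}\sum_{\xi\in T}k_\xi\chi_\xi(t),\qquad
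\tilde b(\xi)=\frac1{\lambda\sqrt D}\sum_{t\in E_0}k'_t\chi_\xi(t)
\]
have means $a$ and $b$. Define $\tilde P,\tilde Q$ from $\tilde a,\tilde b$ just
as $P,Q$ were defined from $a,b$, keeping the same sets $E^*,T^*$. The following
estimate is proved in the next section.

\begin{lemma}\label{lem:noise}
$\E\|\tilde P\tilde Q-PQ\|_{\op}\le C\sqrt\delta$, where $C$ does not depend on
$c_0$.
\end{lemma}

If $c_0$ is small enough, Markov's inequality now provides an outcome with
\[
\|\tilde P\tilde Q-PQ\|_{\op}\le\gamma/64
\qquad\text{and}\qquad\sum k_\xi+\sum k'_t\le8\lambda D .
\]
For this outcome the contraction $\tilde P\tilde Q$ costs at most
$\gamma^{-C}D\log m$. Let $\mathcal V$ be the span of its right singular vectors
with singular value above $\gamma/32$. By \eqref{eq:PQ} and Weyl's inequality,
$\dim\mathcal V\le CD/\gamma^6$. Also by \eqref{eq:PQ}, the projection of
$f_{T_1}$ on $\mathcal V$ has norm at least
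$\gamma/8-\gamma/64-\gamma/32\ge\gamma/16$. Fix a $\frac12$-net of the unit
sphere of $\mathcal V$ with at most $5^{2\dim\mathcal V}$ elements. One of them
satisfies \eqref{eq:v}, and naming it costs $O(D/\gamma^6)$. \qed

\subsection{Proof of Lemma~\ref{lem:noise}}\label{sec:noise}

The operators $H_1=\tilde P-P$ and $H_2=\tilde Q-Q$ are self-adjoint
contractions, and
\[
\tilde P\tilde Q-PQ=H_1H_2+(QH_1)^*+PH_2 .
\]
So it suffices to show that $\E\|X\|_{\op}^2\le C\delta$ when $X$ is $H_1H_2$,
$QH_1$ or $PH_2$. We shall test $X$ on a random matrix that depends smoothly on
the sample, and then compute with commutation relations.

\paragraph{Poisson calculus.}
Let $(k_x)$ be the family of all our Poisson variables, and $\mu_x$ their means.
On functions of $k=(k_x)$ define
\[
\partial_xF(k)=\sqrt{\mu_x}\,\big(F(k+e_x)-F(k)\big).
\]
The adjoint in $L^2(\PP)$ is
$\partial_x^*F(k)=\mu_x^{-1/2}k_xF(k-e_x)-\sqrt{\mu_x}F(k)$. On polynomials one
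checks directly that
\begin{equation}\label{eq:ccr}
[\partial_x,\partial_y^*]=1_{x=y},\qquad
k_x-\mu_x=\sqrt{\mu_x}\,(\partial_x+\partial_x^*)+\partial_x^*\partial_x .
\end{equation}
Products of Charlier polynomials form an orthogonal basis of $L^2(\PP)$, and
$\partial_x^*\partial_x$ multiplies each of them by its degree in $k_x$; see
\cite[Chapter 18]{LP}. Let $\mathcal P$ be the space of polynomials of total
degree at most $J$. It follows that
\begin{equation}\label{eq:number}
\sum_x\|\partial_xF\|^2\le J\|F\|^2\quad(F\in\mathcal P),\qquad
\operatorname{dist}(F,\mathcal P)^2\le\frac1J\sum_x\|\partial_xF\|^2\quad(F\text{ bounded}).
\end{equation}
All of this applies coordinatewise to vector-valued functions. We write
$\partial_\xi$ for $\xi\in T$ and $\partial'_t$ for $t\in E_0$ to distinguish
the two families.

For a random $m\times m$ matrix $\Theta$ put $\|\Theta\|^2=\E\|\Theta\|_{\HS}^2$.
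Its row with index $t\in G$ is denoted $\Theta(t)\in L^2(\PP;\C^m)$. Operators on
$\ell_2(G)$, including the Fourier transform, act on $\Theta$ from the left.

\paragraph{A smooth test matrix.}
Let $Y=\nu X^*X$ and $\Psi=e^Y/\|e^Y\|_{\HS}$. The eigenvalues of $\Psi^2$ form a
probability vector, whose entropy is at most $\log m$. Hence
$\tr(X^*X\Psi^2)\ge\|X\|_{\op}^2-(\log m)/(2\nu)$, and so
\begin{equation}\label{eq:gibbs}
\E\|X\|_{\op}^2\le\|X\Psi\|^2+\delta .
\end{equation}
Increasing one $k_x$ by $1$ changes each of $H_1$, $H_2$ and $X$ by at most
$\kappa=4/(\gamma\lambda\sqrt D)$ in operator norm, and
$\kappa^2\sum\mu_x\le1$. Along any path of Hermitian matrices $Y$, Duhamel's
formula and H\"older's inequality for Schatten norms give
\[
\|(e^Y)'\|_{\HS}\le\int_0^1\|e^{uY}Y'e^{(1-u)Y}\|_{\HS}\,du\le\|Y'\|_{\op}\|e^Y\|_{\HS}.
\]
Thus $\Psi$ changes by at most $2\nu\kappa$ in Hilbert--Schmidt norm. If
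$\Theta$ is any of $H_1\Psi$, $H_2\Psi$, $H_1X\Psi$, then $\Theta$ changes by at
most $4\nu\kappa$. Hence $\sum_x\|\partial_x\Theta\|^2\le16\nu^2=\delta^2J$, and
by \eqref{eq:number},
\begin{equation}\label{eq:lowdeg}
\operatorname{dist}(\Theta,\mathcal P)\le\delta .
\end{equation}

\paragraph{The range of $H_1$.}
For $t\in G$ and $\sigma\in\{+,-\}$ put
\[
d_\sigma(t)=s^{-1/2}\sum_{\xi\in T}\chi_{\sigma\xi}(t)\,\partial_\xi,\qquad
N_t=\sum_\sigma d_\sigma(t)^*d_\sigma(t).
\]
The operator $N_t$ is positive semidefinite and preserves the finite-dimensional
space $\mathcal P$. Let $\Pi_t^\flat$ and $\Pi_t^\sharp$ be the orthogonal
projections onto the sums of its eigenspaces in $\mathcal P$ with eigenvalues at
most $1/\delta$ and above $1/\delta$, respectively. By \eqref{eq:ccr},
multiplication by $\tilde a(t)-a(t)$ is the operator
\[
\lambda^{-1/2}\big(d_+(t)+d_-(t)^*\big)
+\frac1{\lambda\sqrt D}\sum_{\xi\in T}\chi_\xi(t)\,\partial_\xi^*\partial_\xi .
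\]
Also $\|d_-(t)^*F\|^2\le\|d_-(t)F\|^2+\|F\|^2$. So for $F$ in the range of
$\Pi_t^\flat$,
\[
\|(\tilde a(t)-a(t))F\|
\le\Big(\sqrt{\frac{2(1+1/\delta)}\lambda}+\frac J{\lambda\sqrt D}\Big)\|F\|
\le\frac{\gamma\delta}4\|F\| .
\]
The operator $H_1$ multiplies row $t$ by a real random variable $H_1(t)$ with
$|H_1(t)|\le4|\tilde a(t)-a(t)|/\gamma$. Therefore $H_1(t)\Pi_t^\flat$ has norm
at most $\delta$, and so does its adjoint $\Pi_t^\flat H_1(t)$.

Let $\Theta$ be $H_1\Psi$ or $H_1X\Psi$. Put
$\Theta^\sharp(t)=\Pi_t^\sharp\Theta(t)$ and
$\Phi_\sigma(t)=d_\sigma(t)N_t^{-1}\Theta^\sharp(t)\in\mathcal P$. The last bound
and \eqref{eq:lowdeg} give the first of the following statements, and the others
follow from the definitions:
\begin{equation}\label{eq:decomp}
\|\Theta-\Theta^\sharp\|\le2\delta,\qquad\|\Theta^\sharp\|\le1,\qquad
\Theta^\sharp(t)=\sum_\sigma d_\sigma(t)^*\Phi_\sigma(t),\qquad
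\sum_\sigma\|\Phi_\sigma\|^2\le\delta .
\end{equation}
The same argument applies to the Fourier transform of $H_2\Psi$, with $E_0$,
$\ell$ and $\partial'_t$ in place of $T$, $s$ and $\partial_\xi$.

\paragraph{The term $X=H_1H_2$.}
Here $\|X\Psi\|^2=\ip{\Theta_1}{\Theta_2}$, where $\Theta_1=H_1X\Psi$ and
$\Theta_2=H_2\Psi$. By \eqref{eq:decomp}, this is at most
$4\delta+|\ip{\Theta_1^\sharp}{\Theta_2^\sharp}|$. Let $\mathsf M_\xi$ be
multiplication by $\chi_\xi$. Let $\mathsf T_t$ be the translation
$g\mapsto g(\cdot+t)$, which is the Fourier multiplier with symbol $\chi_t$.
Then
\[
\Theta_1^\sharp=s^{-1/2}\sum_\sigma\sum_{\xi\in T}\mathsf M_{-\sigma\xi}\,\partial_\xi^*\Phi_\sigma,
\qquad
\Theta_2^\sharp=\ell^{-1/2}\sum_{\sigma'}\sum_{t\in E_0}\mathsf T_{-\sigma't}\,(\partial'_t)^*\Phi'_{\sigma'} .
\]
The operators $\partial_\xi^*$ and $\partial'_t$ commute, while
$\mathsf T_{-t}\mathsf M_\xi=\overline{\chi_\xi(t)}\,\mathsf M_\xi\mathsf T_{-t}$.
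So the contribution of $\sigma=\sigma'=-$ to the inner product is
\[
\frac1{\sqrt{s\ell}}\sum_{\xi\in T}\sum_{t\in E_0}\overline{\chi_\xi(t)}\,
\ip{\mathsf T_{-t}\partial'_t\Phi_\sigma}{\mathsf M_{-\xi}\partial_\xi\Phi'_{\sigma'}} .
\]
The other three contributions have the same form, with the sign of $\xi$ or $t$
changed in $\chi$, $\mathsf M$ and $\mathsf T$. In each inner product the first
vector depends only on $t$ and the second only on $\xi$. The matrix
$(\chi_\xi(t))$ has norm at most $\sqrt m$. By \eqref{eq:number}, each
contribution therefore has modulus at most
\[
D^{-1/2}\Big(\sum_t\|\partial'_t\Phi_\sigma\|^2\Big)^{1/2}
\Big(\sum_\xi\|\partial_\xi\Phi'_{\sigma'}\|^2\Big)^{1/2}
\le\frac J{\sqrt D}\,\|\Phi_\sigma\|\,\|\Phi'_{\sigma'}\| .
\]
Since $D\ge J^2$, the four contributions add up to at most $2\delta$. Hence
$\|X\Psi\|^2\le6\delta$.

\paragraph{The terms $X=QH_1$ and $X=PH_2$.}
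By symmetry it suffices to treat $QH_1$. Let $\Theta=H_1\Psi$, and put
\[
\psi(\zeta)=\|\widehat{\Theta^\sharp}(\zeta)\|^2
=\frac1m\sum_{t,t'}\overline{\chi_\zeta(t-t')}\,\ip{\Theta^\sharp(t)}{\Theta^\sharp(t')} .
\]
Then $\|\psi\|_1\le1$ and
$\|Q\Theta^\sharp\|^2=\sum_{\zeta\notin T^*}q(\zeta)^2\psi(\zeta)$. Write
$\Xi_\xi=\sum_\sigma\mathsf M_{-\sigma\xi}\Phi_\sigma$. By \eqref{eq:decomp} and
\eqref{eq:ccr},
\[
\ip{\Theta^\sharp(t)}{\Theta^\sharp(t')}
=\frac1s\sum_{\xi\in T}\ip{\Xi_\xi(t)}{\Xi_\xi(t')}
+\sum_{\sigma,\sigma'}\ip{d_{\sigma'}(t')\Phi_\sigma(t)}{d_\sigma(t)\Phi_{\sigma'}(t')} .
\]
Split $\psi=\psi_1+\psi_2$ accordingly. The first part is
$\psi_1(\zeta)=s^{-1}\sum_{\xi\in T}\|\widehat{\Xi_\xi}(\zeta)\|^2$. It is
nonnegative, and $\|\psi_1\|_1\le2\delta$. Hence $\psi_2$ is real, and
$\|\psi_2\|_1\le2$. By orthogonality of characters and \eqref{eq:number},
\[
\sum_{t'}\|d_{\sigma'}(t')F\|^2=\frac ms\sum_{\xi\in T}\|\partial_\xi F\|^2
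\le\frac{mJ}s\|F\|^2\qquad(F\in\mathcal P).
\]
So Cauchy--Schwarz gives
\[
\|\psi_2\|_W\le\frac1m\sum_{\sigma,\sigma'}\sum_{t,t'}\|d_{\sigma'}(t')\Phi_\sigma(t)\|^2
\le\frac{2J\delta}s\le\frac Js .
\]
Thus \eqref{eq:regular} applies to $\psi_2$, and
$\|Q\Theta^\sharp\|^2\le7\delta$. It follows that
$\|X\Psi\|\le\sqrt{7\delta}+2\delta$.

In all three cases \eqref{eq:gibbs} gives $\E\|X\|_{\op}^2\le C\delta$. This
proves Lemma~\ref{lem:noise}, and completes the proofs of
Theorems~\ref{th:main} and~\ref{th:lower}. \qed

\subsection{Proof of Theorem~\ref{th:sharp}}

If $x_0=h\ne0$ lies in the kernel of $A$ and $\epsilon=0$, then $x^\sharp=0$, and
\eqref{eq:crt} gives $S\le C_2^2\|h\|_1^2/\|h\|_2^2$. It therefore suffices to
find, with probability above $1/2$, a kernel vector with
$\|h\|_1^2/\|h\|_2^2\le C\max(1,n/\log m)$. This ratio never exceeds $m$, so we
may assume that $m$ is large.

Suppose first that $n\le\sqrt m$. By the theorem of Garnaev and Gluskin
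\cite{GG}, every subspace of $\mathbb R^m$ of codimension at most $k<m$ contains
a vector $h\ne0$ with $\|h\|_1^2/\|h\|_2^2\le C\max(1,k/\log(em/k))$. Apply this
with $k=2n$ to the real vectors in the kernel.

Now suppose that $\sqrt m<n\le m/2$. Let $\ell=\lceil m\log m/(16n)\rceil$, and
take $\lfloor m/(2\ell)\rfloor\ge c\sqrt m/\log m$ disjoint intervals of length
$2\ell$ in $\Z_m$. Each is disjoint from $\Omega$ with probability at least
\[
\Big(1-\frac n{m-2\ell}\Big)^{2\ell}\ge e^{-4\ell n/m}\ge e^{-2}m^{-1/4}.
\]
Sampling without replacement is negatively associated \cite{JP}. So the
probability that $\Omega$ meets all the intervals is at most the product of the
individual probabilities, which tends to $0$. On an interval that $\Omega$
misses, place the triangular function $f(t)=(\ell-|t-t_0|)_+$. Then $h=\hat f$
lies in the kernel. Since $f$ is a translate of a positive definite function,
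$\|h\|_1=\sqrt m\,\ell$. Also $\|h\|_2^2\ge2\ell^3/3$. Hence
$\|h\|_1^2/\|h\|_2^2\le3m/(2\ell)\le24n/\log m$. \qed

%----------------------------------------------------------------------
\section{Discussion}

Theorems~\ref{th:main} and~\ref{th:sharp} determine, up to a constant factor,
the range of $S$ in which the stability estimate of \cite{CRT} holds for the
discrete Fourier transform. The constants in the proof are very large, and the
result does not predict the constants seen in practice.

We have not proved the two-sided restricted isometry property with $S\log m$
rows. The estimate \eqref{eq:z} allows exceptional sets $B_j$ that are small but
depend on $f$. These sets do no harm to a lower bound on $\|f|_\Omega\|_2$. An
upper bound would require showing that $\Omega$ cannot concentrate on them. For
the two-sided property, the bound of \cite{BIK} remains the best that we know.

The number $r$ of generators enters the argument at a single point, the cost of
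naming the subgroup $H$ in Lemma~\ref{lem:energy}. The case of large $D$ is
uniform over all finite abelian groups. The abundance of subgroups, which
produces the lower bound of \cite{BLLMR} for the Walsh matrix, is thus the only
obstacle to recovery from $S\log m$ random Fourier coefficients.

%----------------------------------------------------------------------
\begin{thebibliography}{99}\small

\bibitem{BLM} A.~S. Bandeira, M.~E. Lewis and D.~G. Mixon, Discrete uncertainty
principles and sparse signal processing, \emph{J. Fourier Anal. Appl.} 24 (2018).

\bibitem{BLLMR} J.~B{\l}asiok, P.~Lopatto, K.~Luh, J.~Marcinek and S.~Rao, An
improved lower bound for sparse reconstruction from subsampled Walsh matrices,
\emph{Discrete Analysis} 2023:3.

\bibitem{Bou} J.~Bourgain, An improved estimate in the restricted isometry
problem, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in
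Math. 2116, Springer, 2014.

\bibitem{BS} M.~Bo\.zejko and R.~Speicher, An example of a generalized Brownian
motion, \emph{Comm. Math. Phys.} 137 (1991).

\bibitem{BIK} W.~Burstein, A.~Iosevich and B.~Krause, Fourier ratio and
restricted isometry via entropic descent, arXiv:2609.22568 (2026).

\bibitem{BIK2} W.~Burstein, A.~Iosevich and B.~Krause, A hierarchical
online-compression approach to proportional subsets of bounded orthonormal
systems, arXiv:2610.39025 (2026).

\bibitem{CZ} T.~T. Cai and A.~Zhang, Sparse representation of a polytope and
recovery of sparse signals and low-rank matrices, \emph{IEEE Trans. Inform.
Theory} 60 (2014).

\bibitem{CRT0} E.~Cand\`es, J.~Romberg and T.~Tao, Robust uncertainty
principles: exact signal reconstruction from highly incomplete frequency
information, \emph{IEEE Trans. Inform. Theory} 52 (2006).

\bibitem{CRT} E.~Cand\`es, J.~Romberg and T.~Tao, Stable signal recovery from
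incomplete and inaccurate measurements, \emph{Comm. Pure Appl. Math.} 59 (2006).

\bibitem{CT} E.~Cand\`es and T.~Tao, Near-optimal signal recovery from random
projections: universal encoding strategies?, \emph{IEEE Trans. Inform. Theory}
52 (2006).

\bibitem{CL} N.~Cesa-Bianchi and G.~Lugosi, \emph{Prediction, Learning, and
Games}, Cambridge University Press, 2006.

\bibitem{Cha} M.-C. Chang, A polynomial bound in Freiman's theorem, \emph{Duke
Math. J.} 113 (2002).

\bibitem{CGV} M.~Cheraghchi, V.~Guruswami and A.~Velingker, Restricted isometry
of Fourier matrices and list decodability of random linear codes, \emph{SIAM J.
Comput.} 42 (2013).

\bibitem{DG} M.~E. Davies and R.~Gribonval, Restricted isometry constants where
$\ell^p$ sparse recovery can fail for $0<p\le1$, \emph{IEEE Trans. Inform.
Theory} 55 (2009).

\bibitem{FK} A.~Frieze and R.~Kannan, Quick approximation to matrices and
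applications, \emph{Combinatorica} 19 (1999).

\bibitem{GG} A.~Garnaev and E.~Gluskin, The widths of a Euclidean ball,
\emph{Dokl. Akad. Nauk SSSR} 277 (1984).

\bibitem{HR} I.~Haviv and O.~Regev, The restricted isometry property of
subsampled Fourier matrices, in \emph{Geometric Aspects of Functional Analysis},
Lecture Notes in Math. 2169, Springer, 2017.

\bibitem{Hoe} W.~Hoeffding, Probability inequalities for sums of bounded random
variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).

\bibitem{JP} K.~Joag-Dev and F.~Proschan, Negative association of random
variables with applications, \emph{Ann. Statist.} 11 (1983).

\bibitem{KT} B.~S. Kashin and V.~N. Temlyakov, A remark on compressed sensing,
\emph{Math. Notes} 82 (2007).

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process},
Cambridge University Press, 2017.

\bibitem{Pis} G.~Pisier, Remarques sur un r\'esultat non publi\'e de B.~Maurey,
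\emph{S\'eminaire d'Analyse Fonctionnelle 1980--1981}, \'Ecole Polytechnique.

\bibitem{RV} M.~Rudelson and R.~Vershynin, On sparse reconstruction from Fourier
and Gaussian measurements, \emph{Comm. Pure Appl. Math.} 61 (2008).

\bibitem{San0} T.~Sanders, On a theorem of Shkredov, arXiv:0807.5100.

\bibitem{San} T.~Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5
(2012).

\bibitem{SS} T.~Schoen and I.~D. Shkredov, Additive dimension and a theorem of
Sanders, arXiv:1404.2044.

\bibitem{SY} I.~D. Shkredov and S.~Yekhanin, Sets with large additive energy and
symmetric sets, arXiv:1004.2294.

\bibitem{Tal} M.~Talagrand, Selecting a proportion of characters, \emph{Israel
J. Math.} 108 (1998).

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive Combinatorics}, Cambridge
University Press, 2006.

\bibitem{YOGD} W.~Yin, S.~Osher, D.~Goldfarb and J.~Darbon, Bregman iterative
algorithms for $\ell_1$-minimization with applications to compressed sensing,
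\emph{SIAM J. Imaging Sci.} 1 (2008).

\end{thebibliography}
\end{document}
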